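# Semisimplicity of the intersection cohomology of unitary Shimura varieties

Claude

*Autonomous unpublished manuscript*

This paper studies the intersection cohomology of the Baily–Borel compactification of a unitary Shimura variety as a Galois representation, rather than as a class in a Grothendieck group.

Let $E$ be an imaginary quadratic field and $G=\mathbf{GU}(p,q)$, with $p\ge q\ge 1$ and $n=p+q\ge 3$ (the other signatures give points and curves). Let $V$ be an irreducible algebraic representation of $G_{\mathbb C}$ and $K$ a neat open compact subgroup of $G(\mathbb A_f)$. Given a prime $\ell$ and an isomorphism $\iota:\mathbb C\simeq\overline{\mathbb Q}_\ell$, put
$$IH^j(K)=H^j\big(M^K(G,\mathcal X)^*_{\overline{\mathbb Q}},IC^KV\big).$$
The main theorem of Morel's book ([Mo], theorem 8.4.3) computes the traces of Frobenius–Hecke operators on these spaces, so it determines them up to semisimplification. The conjecture of Grothendieck and Serre predicts that semisimplifying loses nothing. We prove the following.

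**Theorem A.** *For every $K$ and $V$, there is a set of primes $\ell$ of positive density such that, for every $\iota$ and $j$, the representation $IH^j(K)$ of $\mathrm{Gal}(\overline{\mathbb Q}/E)$ is semisimple. If $n\le 6$, this set can be taken of density one.*

For these primes, Morel's formula therefore gives the isomorphism class of $IH^j(K)$. The endoscopic, non-tempered and residual parts of the cohomology are all included.

Theorem A follows from a more precise statement. The space $IH^j(K)$ is a direct sum of pieces $IH^j(K)_\psi$ indexed by parameters $\psi$. Each parameter is built from cuspidal representations $\pi_i$ of general linear groups, which have Galois representations $r_i$ (see section 1).

**Theorem B.** *There is a set $\mathcal L$ of primes of density one, depending on $K$ and $V$, such that $IH^j(K)_\psi$ is semisimple whenever $\ell\in\mathcal L$ and all the $r_i$ attached to $\psi$ are irreducible.*

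*If there is only one $r_i$, and it is irreducible on every open subgroup, the conclusion holds for every $\ell$.*

One would like theorem A for every $\ell$, and we do not prove this. Our argument uses congruences that we control only for $\ell\in\mathcal L$, and it takes the irreducibility of the $r_i$ from [PT] and [Xi]. Further cases of irreducibility at a set of density one are proved in [FW] and [Da], and theorem B applies to them.

The later work on Morel's formula in [Zh] and [KSZ] also concerns traces. The closest results on semisimplicity are those of Nekovář for quaternionic Shimura varieties ([Ne1]), Fayad and Nekovář for unitary ones ([FN]), and Lee for some others of abelian type ([Le]). They extend the method of Boston, Lenstra and Ribet ([BLR]), which is based on the Eichler–Shimura relation. The article [FN] allows general CM fields. It treats a part of the cohomology, under hypotheses on the Galois representation, and is most complete in signature $(n-1,1)$. The Eichler–Shimura relation cannot suffice in general, since it holds on every extension of two different constituents of an endoscopic piece.

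We exclude such extensions by deforming $\psi$. A non-trivial extension gives a class in a Bloch–Kato Selmer group. We show that this group can be killed by twisting the constituents of $\psi$ by characters of $\ell$-power order, so that the cohomology of the twisted parameter is semisimple. Morel's formula shows that the twisted parameters fill out a free module over a group algebra. This allows us to carry semisimplicity back to $\psi$.

Several ingredients are borrowed. The use of zero weights in section 1 comes from [Ne1], and the algebra in lemma 1.1 from Xiao and Zhu ([XZ]). Section 3 adapts the weighted cohomology of [GHM]. Section 4 uses Taylor–Wiles primes with the parahoric levels of Thorne ([Th1]). Lowering Selmer ranks by twisting is an idea of Mazur and Rubin ([MR]); we do it through a height pairing in the sense of [Ne2]. Auxiliary primes with converging Frobenius elements are also used in [No].

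Section 1 attaches Selmer classes to extensions, and section 2 constructs the twists. Sections 3 and 4 construct the free module. Section 5 contains the Galois cohomology, and section 6 proves the two theorems.

## 1. Parameters and extensions

We write $\Gamma_F$ for the absolute Galois group of a number field $F$, $\varepsilon$ for the cyclotomic character and $c$ for a complex conjugation.

As $IH^j(K)$ is a direct factor of the cohomology at any smaller level, we may shrink $K$. So assume that $K=K_S\prod_{v\notin S}G(\mathbb Z_v)$, where the finite set $S$ contains the primes at which $E$ or the auxiliary character of [Mo] 2.3.2 ramifies. Assume also that the characteristic function of $K_S$ satisfies condition (H) of [Mo] 8.4. This is true for small $K_S$, and condition (H) is automatic at split primes.

A *parameter* is a Galois-stable automorphic representation
$$\psi=\chi\otimes\big(\boxplus_{i\in I}\pi_i[a_i]\big)$$
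of $G(\mathbb A_E)=\mathbb A_E^\times\times \mathbf{GL}_n(\mathbb A_E)$, with the infinitesimal character determined by $V$. Here $\pi_i$ is a conjugate self-dual cuspidal representation of $\mathbf{GL}_{n_i}(\mathbb A_E)$, and $\pi_i[a_i]$ is the associated discrete representation of $\mathbf{GL}_{n_ia_i}(\mathbb A_E)$. If $v$ splits in $E$, then $\psi$ gives a representation $\psi_v$ of $G(\mathbb Q_v)$. We use the following facts, in which $K'$ is any neat level.

**(a)** The Hecke algebra acts semisimply on $IH^j(K')$, by Zucker's conjecture. We have $IH^j(K')=\bigoplus_\psi IH^j(K')_\psi$, where the spherical Hecke algebra at a split prime $v$ acts on the $\psi$-part as on $\psi_v$ ([Mo] 8.5, [Sh]). By the decomposition theorem for a compactified Kuga–Sato variety, $IH^j(K')$ is de Rham and pure, of weight $j$ plus a constant.

**(b)** There is a semisimple de Rham representation $r_i$ of $\Gamma_E$ that corresponds to $\pi_i|\det|^{(a_i-n)/2}$ at every finite place. Its Weil–Deligne representations are pure of weight $w_i=n-a_i$, and a symmetric pairing gives $r_i^c\simeq r_i^\vee\varepsilon^{-w_i}$ ([BLGGT] theorem 2.1.1, [Ca]). At each embedding, the representation
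$$\rho=\bigoplus_i\bigoplus_{e=0}^{a_i-1}r_i(-e)$$
has $n$ distinct Hodge–Tate weights.

**(c)** Let $f$ satisfy condition (H), and let $\Phi_\wp$ be a Frobenius element above a split prime where $f$ is the unit. After separating Hecke eigenvalues, theorem 8.4.3 and proposition 8.2.3 of [Mo] give, for $m\in\mathbb Z$,
$$\sum_j(-1)^j\mathrm{Tr}\big(f\Phi_\wp^m,IH^j(K')_\psi\big)=\sum_Jc_J(\psi,f)\,\mathrm{Tr}\big(s_J\Phi_\wp^m,R(\psi)\big).\tag{1}$$
Here $R(\psi)$ is the twist of $\bigwedge^p\rho^\vee$ by an algebraic character. The index $J$ runs over a collection of subsets of $I$ that depends only on the numbers $n_ia_i$. The involution $s_J$ is induced by $-1$ on the $r_i(-e)$ with $i\in J$ and by $1$ on the others. The coefficients do not depend on $\wp$ or $m$; we recall their form in lemma 4.3. By (1) and purity, every irreducible constituent of $IH^j(K')_\psi$ occurs in $R(\psi)$.

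We also need two facts on Selmer groups. Let $W$ be a de Rham representation of $\Gamma_F$ whose Weil–Deligne representations are all pure of weight $0$. Then
$$H^1_f(F_v,W)=H^1(F_v,W),\quad H^1_f(F_v,W^\vee(1))=0\quad(v\nmid\ell),\qquad H^1_f(F_v,W)=H^1_g(F_v,W)\quad(v\mid\ell).\tag{2}$$
If $W$ has no invariants, Poitou–Tate duality gives
$$\dim H^1_f(F,W)-\dim H^1_f(F,W^\vee(1))=\nu(W)-\sum_{v\mid\infty}\dim H^0(F_v,W).\tag{3}$$
Here $\nu(W)$ counts the negative Hodge–Tate weights at all the embeddings of $F$, the weight of $\varepsilon$ being $-1$.

Fix $\psi$ and put $r=\varepsilon\oplus\bigoplus_ir_i$. By a theorem of Serre, there is a number field $L\supset E$, Galois over $\mathbb Q$ and independent of $\ell$ and $\iota$, such that the Zariski closure $\mathcal G$ of $r(\Gamma_L)$ is connected. This group is reductive. It contains the weight cocharacter $w$, because every invariant tensor has weight $0$. It also contains the Hodge–Tate cocharacters, by Sen's theorem.

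At a fixed embedding, the numbers $2h-w_i$, for $i\in I$ and $h$ a Hodge–Tate weight of $r_i$, are pairwise distinct. Otherwise two of the segments $[h,h+a_i-1]$ would have the same midpoint and would overlap. Hence
$$\bigoplus_ir_i|_{\Gamma_L}=\bigoplus_{b\in B}r_b,$$
where the *blocks* $r_b$ are irreducible and pairwise non-isomorphic.

Let $Z=\mathbb G_m^B$ be the torus of block scalars, and $\Lambda=X_*(Z)$. For $d\in\Lambda^\vee$, let $W_d$ be the part of $\mathrm{End}(\bigwedge^p\rho)$ on which $Z$ acts by $d$ and $w$ acts trivially. The center of $\mathcal G$ acts on $W_d$ by a character. Let $\mathcal D$ be the finite set of $d$ for which $W_d\ne0$ and this character is non-trivial. Then $0\notin\mathcal D$.

If $d\in\mathcal D$, a maximal torus of $\mathcal G$ fixes no non-zero vector of $W_d$. If $d\notin\mathcal D$, it fixes a non-zero vector in every irreducible constituent of $W_d$, because the highest weight lies in the root lattice.

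**Lemma 1.1.** *Let $v\ne\ell$ be a split prime where $K'$ is hyperspecial, and let $\wp\mid v$. If $\rho(\Phi_\wp)$ has distinct eigenvalues, then $\Phi_\wp$ acts semisimply on $IH^j(K')_\psi$.*

*Proof.* The boundary has codimension $n-1\ge2$, so [CHZ] theorem 1.2 and remark 1.3 apply. They identify the intersection cohomology at infinite level at $v$, up to shift and twist, with the restriction to the neutral stratum of $T_\mu\mathcal F$, for a complex $\mathcal F$ on $\mathrm{Bun}_G$. The identification is equivariant for $G(\mathbb Q_v)$ and the Weil group.

Let $\mathcal J$ be the algebra of equivariant maps $\widehat G\to\mathrm{End}(r_\mu)$. Evaluation at $\Phi_\wp$ makes $\mathcal J$ act on the vector bundle defined by $r_\mu$ on the stack of local parameters. Through the spectral action ([FS] theorem X.0.1), it then acts on $IH^j(K')$. Up to a scalar, $\Phi_\wp$ acts as the tautological element of $\mathcal J$. The invariant functions on $\widehat G$ act through the Satake isomorphism ([FS] IX.6, IX.7).

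So, on the eigenspace of the Satake parameter of $\psi_v$, the algebra $\mathcal J$ acts through its fiber at a regular semisimple class. This fiber is $\mathrm{End}_{\widehat T}(r_\mu)$. It is a product of fields because $r_\mu$ is minuscule. $\square$

If $\alpha=(\alpha_b)_{b\in B}$ is a family of characters of $\Gamma_L$, put $\alpha^d=\prod\alpha_b^{d_b}$.

**Proposition 1.2.** *Let $\psi'$ be a parameter with the same $a_i$ as $\psi$, such that $r'_i|_{\Gamma_L}$ is obtained from $r_i|_{\Gamma_L}$ by twisting each block $r_b$ by a character $\alpha_b$ of finite order. Let $H\subset IH^j(K')_{\psi'}$ be a Galois submodule that is not semisimple.*

*Then there are $d\in\mathcal D$, an irreducible $W\subset W_d\otimes\alpha^d$ and a non-zero class in $H^1_f(L,W)$. This class is represented by a cocycle that factors through the image of $\Gamma_L$ in $\mathbf{GL}(H)\times\mathcal G$.*

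*Proof.* Let $\widetilde{\mathcal G}$ be the Zariski closure of that image. Its unipotent radical $U$ is non-trivial and embeds in $\mathbf{GL}(H)$.

A general element of $\mathcal G$ has distinct eigenvalues on $\rho$, since the Hodge–Tate weights are distinct. By lemma 1.1 and the Chebotarev theorem, the semisimple elements are Zariski dense in $\widetilde{\mathcal G}^0$. So its Cartan subgroups are tori, and a maximal torus fixes no non-zero vector in $\mathrm{Lie}\,U$.

Let $W$ be an irreducible quotient of $U/[U,U]$ under $\widetilde{\mathcal G}$. It is a constituent of $\mathrm{End}(H)$, hence of some $W_d\otimes\alpha^d$ by (c). The previous paragraph forces $d\in\mathcal D$.

A Levi decomposition of $\widetilde{\mathcal G}$ gives a cocycle $\widetilde{\mathcal G}\to W$. It is not a coboundary, because it is non-zero on $U$. The corresponding extension is an algebraic representation of $\widetilde{\mathcal G}$, so it is de Rham and almost everywhere unramified. It does not split on the dense subgroup $\Gamma_L$, and its class is in $H^1_f$ by (2). $\square$

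If $B$ has one element, then $\mathcal D$ is empty. This proves the last assertion of theorem B.

## 2. Twists of a parameter

**Lemma 2.1.** *For $\ell$ in a set of density one and every $\iota$:*

*(i) if $r_i$ is irreducible, then its reduction $\bar r_i$ is irreducible on $\Gamma_{E(\mu_\ell)}$;*

*(ii) there is $\sigma_0\in\Gamma_{L(\mu_\ell)}$ with distinct eigenvalues on $\bigoplus_i\bar r_i$.*

*Proof.* Point (i) is [BLGGT] proposition 5.3.2.

For (ii), regard $r$ and its conjugates as a compatible system with coefficients in $\mathbb Q$. By [BLGGT] proposition 5.2.2, for $\ell$ in a set of density one, the image of $\Gamma_L$ contains a subgroup of bounded index in the maximal compact subgroup of the connected center of its Zariski closure. So it contains $w(x)^D$ for every $x\in\mathbb Z_\ell^\times$, with $D$ independent of $\ell$.

The numbers $2h-w_i$ are distinct, so the Chebotarev theorem, applied at one $\ell$, gives a prime of $L$ with the following property. If $x$ is its norm and $\Phi$ its geometric Frobenius, then the numbers $(\beta^2x^{-w_i})^D$, for $i\in I$ and $\beta$ an eigenvalue of $r_i(\Phi)$, are pairwise distinct. They are algebraic and independent of $\ell$, so they stay distinct modulo all large primes.

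Take $\sigma_0$ with $r(\sigma_0)=r(\Phi)^{2D}w(x)^{-D}$. It has these eigenvalues, and $\varepsilon(\sigma_0)=1$. $\square$

Let $\mathcal L$ be the set of primes that satisfy lemma 2.1 for all the parameters occurring at level $K$, and that are large in the following sense:

- $\ell\notin S$, $\ell>2n+2$, and $\ell$ divides neither the discriminant nor the class number of $L$;
- the $r_i$ are in the Fontaine–Laffaille range, and proposition 3.1 below holds;
- the parameters at level $K$ have distinct eigenvalues modulo every place above $\ell$ on $\mathbb T$, the spherical Hecke algebra at the split primes $v\notin S$ with $v\not\equiv0,1\pmod\ell$.

These conditions exclude finitely many primes. *From now on, $\ell\in\mathcal L$ and all the $r_i$ are irreducible.* We let $k$ be a sufficiently large finite extension of $\mathbb Q_\ell$, with ring of integers $\mathcal O$ and uniformizer $\varpi$.

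The pairing extends $r_i$ to a homomorphism $\tilde r_i:\Gamma_{\mathbb Q}\to(\mathbf{GL}_{n_i}\times\mathbb G_m)\rtimes\mathbb Z/2$ ([BLGGT] 1.1). By conjugation, $\Gamma_{\mathbb Q}$ acts on $\mathrm{ad}\,r_i$, on $\mathcal G$ and on $Z$.

**Lemma 2.2.** *If $W$ is an algebraic representation of $\mathcal G$ of weight $m$, then $W^c\simeq W^\vee\varepsilon^{-m}$ on $\Gamma_L$. Every complex conjugation acts on $\Lambda$ by $-1$. The set $\mathcal D$ is stable under $\Gamma_{\mathbb Q}$, which permutes the $W_d$ accordingly.*

*Proof.* By lemma 2.1(i), and since $\ell>n$, the representation $r_i$ is irreducible on $\Gamma_{E(\mu_{\ell^\infty})}$. Under this hypothesis, the main theorem of [Th2] says that $H^1_f(\mathbb Q,\mathrm{ad}\,r_i)=0$.

By (3), every direct factor $A$ of $\mathrm{ad}\,r_i$ satisfies $\nu(A)\le\dim A^{c=1}$. For $\mathrm{ad}\,r_i$ itself, both sides are $n_i(n_i-1)/2$. So equality holds for every factor, and hence for the submodule
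$$\mathfrak g_1=\mathrm{Lie}(\ker(\varepsilon:\mathcal G\to\mathbb G_m))\subset\bigoplus_i\mathrm{ad}\,r_i.$$

The Hodge–Tate cocharacter is regular, so $\dim\mathfrak g_1^{c=1}$ is the number of positive roots. By the Iwasawa decomposition, an involution with this property acts by $-1$ on a Cartan subalgebra. As $c$ fixes $w$, the first assertion follows by comparing weights.

In particular, the blocks are mutually orthogonal for the pairings, so $c$ inverts $Z$. Finally $\Gamma_E$ permutes the $W_d$, and $W_d^c\simeq W_d^\vee=W_{-d}$. $\square$

Fix $t\in\Lambda$ such that the integers $\langle d,t\rangle$, $d\in\mathcal D$, are non-zero and pairwise distinct. Fix also a basis of $\mathbb Z_\ell(1)$. For a finite set of primes $\Sigma\supset S\cup\{\ell\}$, put
$$L_N(\Sigma)=L\big(\mu_{\ell^N},(\mathcal O_L[1/\Sigma]^\times)^{1/\ell^N}\big).$$

**Definition 2.3.** An *auxiliary prime of level $N$* is a prime $u\notin S\cup\{\ell\}$, together with a place of $\overline{\mathbb Q}$ above it, such that $u$ splits completely in $L_N(S\cup\{\ell\})$ and its Frobenius has distinct eigenvalues on $\bigoplus\bar r_i$.

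Let $\mathfrak u$ be the corresponding prime of $L$, and $\tau_u$ an element of its inertia group that maps to the basis of $\mathbb Z_\ell(1)$. By class field theory, there is a unique character $\delta_{\mathfrak u}:\Gamma_L\to\mathbb Z/\ell^N$, unramified outside $\mathfrak u$, with $\delta_{\mathfrak u}(\tau_u)=1$. Put
$$\delta_u=\mathrm{cores}_{L/\mathbb Q}(t\otimes\delta_{\mathfrak u})\in H^1(\mathbb Q,\Lambda/\ell^N).$$
This class is unramified outside $u$, and $\delta_u(g\tau_ug^{-1})=gt$ for $g\in\Gamma_{\mathbb Q}$. It is locally trivial at $\Sigma$ whenever $u\notin\Sigma$ splits completely in $L_N(\Sigma)$.

A *twist* is a finite set $Q$ of auxiliary primes, of levels $N_u$, together with a character $\zeta$ of $\Delta_Q=\prod_{u\in Q}\mathbb Z/\ell^{N_u}$. We view $\zeta$ as a family of roots of unity $\zeta_u\in\overline{\mathbb Q}_\ell$. It defines a class
$$\alpha=\prod_{u\in Q}\zeta_u^{\delta_u}\in H^1(\mathbb Q,Z(\overline{\mathbb Q}_\ell)).$$
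The restriction of $\alpha$ to $\Gamma_L$ is a family of characters $(\alpha_b)$. We also denote the twist itself by $\alpha$.

**Proposition 2.4.** *There is a parameter $\psi^\alpha$, with the same $a_i$ as $\psi$, whose Galois representations are the $r_i^\alpha=\alpha\cdot r_i$. It is unramified outside $S\cup Q$. At $S\cup\{\infty\}$, its constituents $\chi^\alpha$ and $\pi_i^\alpha$ have the same local components as $\chi$ and $\pi_i$.*

*Proof.* The homomorphism $\alpha\cdot\tilde r_i$ shows that $r_i^\alpha$ is polarized, with the same multiplier as $r_i$. It is isomorphic to $r_i$ locally at $S\cup\{\ell\}$. As $r_i$ is induced from one of its blocks, it has a lattice stable under the values of $\alpha$, so $\bar r_i^\alpha\simeq\bar r_i$.

By [BLGGT] theorem 4.2.1 and lemma 1.4.3, a regular polarized Fontaine–Laffaille representation is automorphic if it is congruent to an automorphic one of the same kind, its reduction is irreducible on $\Gamma_{E(\mu_\ell)}$, and $\ell>2n+2$. This gives $\pi_i^\alpha$. Its local components are given by (b).

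The central character of $\boxplus\pi_i[a_i]$ has been multiplied by an anticyclotomic character of $\ell$-power order. Multiplying $\chi$ by the square root of $\ell$-power order of this character, or by its inverse, restores Galois stability. $\square$

## 3. Weighted cohomology with integral coefficients

Intersection cohomology with integral coefficients is not well behaved in ramified coverings of degree divisible by $\ell$. We replace it by a weighted complex.

Put $\mathbb A'=\mathbb A_f^{S\cup\{\ell\}}$ and $K^\circ=\prod_{v\notin S\cup\{\ell\}}G(\mathbb Z_v)$. A model of $V$ over the integers of a number field, with finitely many primes inverted, gives a $G(\mathbb Z_\ell)$-stable lattice $V_{\mathcal O}$ for all large $\ell$.

**Proposition 3.1.** *For $\ell$ large, there is a complex $C$ of smooth $\mathcal O[G(\mathbb A')]$-modules with the following properties. Let $K'\subset K^\circ$ be open, let $K'\to\Delta$ be a homomorphism to a finite abelian $\ell$-group, with kernel $K''$, and put $C(K',\Delta)=R\Gamma(K',C\otimes\mathcal O[\Delta])$.*

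*(i) The complex $C(K',\Delta)$ is perfect over $\mathcal O[\Delta]$, and its formation commutes with change of coefficients.*

*(ii) The group $\Gamma_E$ acts on its cohomology, compatibly with Hecke operators and with change of level and coefficients. After extension of scalars to $\overline{\mathbb Q}_\ell$, this cohomology is $\big(IH^*(K_SG(\mathbb Z_\ell)K'')\otimes\overline{\mathbb Q}_\ell[\Delta]\big)^{K'}$.*

*(iii) The cohomology of $C(K^\circ,1)$ is torsion-free.*

*Proof.* We work with smooth $G(\mathbb A')$-equivariant sheaves on the limit of the Baily–Borel compactifications of levels $K_SG(\mathbb Z_\ell)K'$, first in the complex topology.

For $1\le m\le q$, let $P_m$ be the standard maximal parabolic subgroup ([Mo] 2.2), $N_m$ its unipotent radical and $Z_m$ the union of the corresponding strata. Let $X_m$ be the complement of $\bigcup_{m'>m}Z_{m'}$, with inclusions $\jmath_m:X_{m-1}\to X_m$ and $\imath_m:Z_m\to X_m$.

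The space $Z_m$ is induced from a $P_m(\mathbb A')$-space $Y_m$ on which $N_m(\mathbb A')$ acts trivially. Choose an integer $a\ge2$, independent of $\ell$, that is close to $1$ at the primes of $S$. Put
$$z_m=\mathrm{diag}(aI_m,I_{n-2m},a^{-1}I_m).$$
This rational element is central in the Levi subgroup and lies in its linear part. For $\ell\nmid a$, it belongs to the finitely many conjugates of $K_SG(\mathbb Z_\ell)$ that occur in the description of $Y_m$. So its image in $P_m(\mathbb A')$ acts trivially on $Y_m$.

It follows that $z_m$ defines an automorphism of the $N_m(\mathbb A')$-coinvariants of any equivariant sheaf on $Y_m$. This is Looijenga's local Hecke operator. Taking coinvariants is exact, because $N_m(\mathbb A')$ is a union of compact groups of pro-order prime to $\ell$.

Call *elementary* a complex obtained from the direct image of $V_{\mathcal O}$ by repeatedly restricting to a stratum and taking direct images. By the local description of the boundary ([GHM], or [Mo] theorem 1.2.3), the stalks on $Y_m$ of its cohomology sheaves are direct limits of sums of groups $H^*(\Gamma,V_{\mathcal O})$. Here $\Gamma$ is an extension of an arithmetic subgroup of a parabolic subgroup of the linear part by a lattice $\Gamma_N\subset N_m(\mathbb Q)$.

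The cohomology of $\Gamma_N$ depends only on its pro-$\ell$ completion, and is filtered by subquotients of $\bigwedge^*\mathrm{Lie}(N_m)^\vee\otimes V_{\mathcal O}$. So $N_m(\mathbb A')$ acts trivially on these stalks, and they are killed by a fixed power of $\prod_{e\in I_m}(z_m-a^e)$. The finite set $I_m\subset\mathbb Z$ depends only on $G$ and $V$. We take $\ell$ so large that the $a^e$, $e\in I_m$, are distinct modulo $\ell$.

Looijenga's purity theorem ([LR]; see also [GHM] theorem 23.2) gives a partition $I_m=I_m^-\sqcup I_m^+$, independent of the level, with the following property. On $\imath_m^*R\jmath_{m*}IC$ with rational coefficients, the exponents $e$ occurring in degrees less than $\mathrm{codim}\,Z_m$ lie in $I_m^-$, and those occurring in the other degrees lie in $I_m^+$.

For a sheaf $\mathcal F$ on $Z_m$, let $\mathcal F^+$ be obtained by taking coinvariants and inverting $\prod_{e\in I_m^-}(z_m-a^e)$. This functor is exact and comes with a map $\mathcal F\to\mathcal F^+$. Define $\mathcal W_0=V_{\mathcal O}$ and
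$$\mathcal W_m=\mathrm{Cone}\big(R\jmath_{m*}\mathcal W_{m-1}\to\imath_{m*}(\imath_m^*R\jmath_{m*}\mathcal W_{m-1})^+\big)[-1],\qquad C=R\Gamma(X_q,\mathcal W_q).$$
For elementary complexes, the map $\mathcal F\to\mathcal F^+$ is the projection on a direct factor. By induction, $\mathcal W_m$ is obtained from elementary complexes by finitely many cones and direct factors.

For an elementary complex, $R\Gamma(K',-\otimes\mathcal O[\Delta])$ computes the cohomology of the same construction at finite level, applied to the local system $V_{\mathcal O}\otimes\mathcal O[\Delta]$. This is constructible of finite Tor-dimension, which proves (i).

After inverting $\ell$, each step is Deligne's truncation, so we obtain $IC$. The construction also makes sense for étale sheaves of $\mathcal O/\varpi^e$-modules on the canonical models over $E$. The comparison theorem and passage to the limit over $e$ give (ii).

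Finally, at level $K$, Deligne's construction can be carried out over the ring of definition of $V$. For large $\ell$, all the stalks that occur in it are torsion-free, and so is its global cohomology. In that case, the truncation by $z_m$ agrees with the truncation by degree, since it does so rationally. This proves (iii). $\square$

## 4. Cohomology at auxiliary level

Let $(Q,\zeta)$ be a twist, with class $\alpha$, and let $u\in Q$. As $u$ splits in $L$, the representation $\psi^\alpha_u$ is parabolically induced from a Levi subgroup with one factor for each block $b$, of rank $a_i\dim r_b$ if $r_b\subset r_i$. The inducing representation has the form
$$\chi'\otimes\bigotimes_b(\Pi_b\otimes\alpha_b\circ\det),\tag{4}$$
where $\chi'$ is a character and $\Pi_b$ is unramified. Modulo $\varpi$, the Satake parameters of distinct $\Pi_b$ are disjoint.

Let $K_{0,u}$ be the corresponding parahoric subgroup. Its Levi part acts on the twisted spherical line of (4) by $\zeta_u^{\lambda_u}$, for a homomorphism $\lambda_u:K_{0,u}\to\mathbb Z/\ell^{N_u}$ independent of $\zeta$. Let $K_0(Q)\subset K^\circ$ be the group with components $K_{0,u}$ at $Q$, and map it to $\Delta_Q$ by $(-\lambda_u)_u$.

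The elements of the Levi subgroup that contract the unipotent radical give a commutative algebra of Hecke operators on $C(K_0(Q),\Delta_Q)$. On admissible representations, these operators act through the Jacquet module. The representation (4) determines a maximal ideal $\mathfrak n_u$ of this algebra, which does not depend on $\zeta$.

By the geometric lemma and the disjointness of the Satake parameters, the $\zeta_u^{\lambda_u}$-eigenspace of $K_{0,u}$ in $\psi^\alpha_u$, localized at $\mathfrak n_u$, has dimension one.

Let $C(Q)$ be the localization of $C(K_0(Q),\Delta_Q)$ at the $\mathfrak n_u$ and at the maximal ideal of $\mathbb T\otimes\mathcal O$ defined by $\psi$. It is a direct factor, so it is perfect. Write $H^j(Q)$ for its cohomology, and put
$$H^j_\alpha=H^j(Q)\otimes_\zeta\overline{\mathbb Q}_\ell,\qquad h^j=\dim IH^j(K)_\psi.$$

**Proposition 4.1.** *The module $H^j(Q)$ is free of rank $h^j$ over $\mathcal O[\Delta_Q]$. For every $\zeta$, the space $H^j_\alpha$ is a Galois submodule of $IH^j(K')_{\psi^\alpha}$ for some $K'$. If $u\notin Q$ is auxiliary, there is a Galois-equivariant isomorphism*
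$$H^j(Q\cup\{u\})\otimes_{\mathcal O[\Delta_{\{u\}}]}\mathcal O\simeq H^j(Q).$$

*Proof.* We use induction on $|Q|$. For $Q=\varnothing$, proposition 3.1(iii) and the choice of $\mathcal L$ show that $H^j(\varnothing)$ is a lattice in $IH^j(K)_\psi$.

In general, lemma 4.2 below shows that a minimal complex of free modules representing $C(Q)$ has rank $h^j$ in degree $j$. By lemma 4.3, for every $\zeta$, the $\psi^\alpha$-part of $H^j(C(Q)\otimes_\zeta\overline{\mathbb Q}_\ell)$ already has dimension $h^j$. So this part is everything, and the differentials vanish at every $\zeta$. As $\mathcal O[\Delta_Q]$ is reduced and $\mathcal O$-flat, they are zero. The last assertion then follows from lemma 4.2. $\square$

**Lemma 4.2.** *Assume the first two assertions of proposition 4.1 for $Q$. Then the trace map at $u$ is a quasi-isomorphism $C(Q\cup\{u\})\otimes^{\mathbf L}_{\mathcal O[\Delta_{\{u\}}]}\mathcal O\to C(Q)$.*

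*Proof.* It suffices to check this modulo $\varpi$. Let $H$ be the cohomology modulo $\varpi$ with Iwahori level at $u$, localized as $C(Q)$ is.

Since $u\equiv1\pmod\ell$, the Iwahori Hecke algebra modulo $\varpi$ is the group algebra of $\mathbb Z^{n+1}\rtimes\mathfrak S_n$. Let $\mathfrak S'\subset\mathfrak S_n$ be the Weyl group of the Levi subgroup. As $\ell>n$, the cohomology groups at hyperspecial and parahoric level are $H^{\mathfrak S_n}$ and $H^{\mathfrak S'}$.

Decompose $H=\bigoplus H_y$ into generalized eigenspaces for $\mathbb Z^{n+1}$. The ideal $\mathfrak n_u$ selects one orbit $\mathfrak S'y_0$. The stabilizer $\mathfrak S''$ of $y_0$ in $\mathfrak S_n$ lies in $\mathfrak S'$, because distinct blocks have disjoint eigenvalues. By the hypothesis on $Q$, the space $H^{\mathfrak S_n}$ is supported on $\mathfrak S_ny_0$. Both sides are thus identified with $H_{y_0}^{\mathfrak S''}$, compatibly with the trace. $\square$

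**Lemma 4.3.** *The $\psi^\alpha$-part of $H^j(C(Q)\otimes_\zeta\overline{\mathbb Q}_\ell)$ has dimension $h^j$.*

*Proof.* For $u\in Q$, choose a function $f_u$ that acts, on the finitely many representations involved, as the projector on the $\zeta_u^{\lambda_u}$-eigenspace localized at $\mathfrak n_u$. Then $\mathrm{Tr}\,\psi^\alpha_u(f_u)=1$. Let $f_0$ be the unit of the Hecke algebra of level $K$, and let $f$ be $f_0$ with its components at $Q$ replaced by the $f_u$.

The trace of $s_J$ on each weight space of $R(\psi^\alpha)$ does not depend on $\alpha$. By (1) and purity, it is therefore enough to show that
$$c_J(\psi^\alpha,f)=c_J(\psi,f_0).$$

The coefficient $c_J$ is a term in the discrete part of the twisted trace formula of a group $\mathbb G_m\times\mathbf{GL}_{n'}\times\mathbf{GL}_{n''}$ over $E$. Up to fixed characters, the representation is induced from $\chi^\alpha$ and the $\Sigma_i=\pi_i^\alpha[a_i]$, those with $i\in J$ being placed in the last factor. The $\pi_i^\alpha$ are pairwise non-isomorphic, so only one twisted Weyl element contributes (cf. the proof of [Mo] lemma 8.5.6).

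The term is thus a constant independent of $\alpha$, times the trace of the test function composed with the Galois involution $\theta$ and with a standard intertwining operator. We factor these two operators.

Take $\theta$ to preserve a pinning. On $\Sigma_i$, it fixes the non-zero factorizable functional obtained by taking the constant term along the cuspidal support and then a Whittaker coefficient. So it is the tensor product of the local operators that fix the local functionals (cf. [Ar] lemma 4.2.3). The intertwining operator is the product of a global normalizing factor and of local normalized operators.

The local traces are as follows.

- At $S\cup\{\infty\}$, they do not depend on $\alpha$, by proposition 2.4.
- Outside $S\cup Q\cup\{\infty\}$, they are equal to $1$.
- At $u\in Q$, the involution exchanges the two places of $E$ above $u$. The two normalized operators are inverse to each other, up to values of central characters at $-1$. These values are $1$, because $\alpha$ has odd order. The transfer at $u$ is a constant term, so the local trace is $\mathrm{Tr}\,\psi_u^\alpha(f_u)=1$.

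By the functional equation and conjugate self-duality, the global normalizing factor is a product of numbers
$$\lim_{s\to0}\frac{L(1-s,\Sigma_i\times\Sigma_{i'}^\vee)}{L(1+s,\Sigma_i\times\Sigma_{i'}^\vee)},\qquad i\ne i'.$$
The function $L(s,\Sigma_i\times\Sigma_{i'}^\vee)$ is a product of translates of $L(s,\pi_i^\alpha\times\pi_{i'}^{\alpha\vee})$ by elements of $\frac12\mathbb Z$. The latter function is entire, and its only possible zero in $\frac12\mathbb Z$ is $\frac12$. So the limit is a power of its root number, with an exponent depending only on $a_i$ and $a_{i'}$.

This root number does not depend on $\alpha$. Its local factors at $S\cup\{\infty\}$ are unchanged, and the product of the two factors above $u\in Q$ is the value at $-1$ of a central character, which is $1$. $\square$

## 5. Selmer groups

For a twist $\alpha$, put
$$\mathrm{sel}(\alpha)=\sum_{d\in\mathcal D}\dim H^1_f(L,W_d\otimes\alpha^d).$$
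Say that $\alpha$ is *separating* if, for some $u_0\in Q$, the numbers $\zeta_{u_0}^{\langle d,t\rangle}$, $d\in\mathcal D$, are pairwise distinct. This property is kept when a prime is added to $Q$. In this section $\alpha$ is fixed, and $k$ contains its values.

**Proposition 5.1.** *There are auxiliary primes $u_N\notin Q$ of level $N$ for every $N$. If $\alpha$ is separating and $\mathrm{sel}(\alpha)>0$, they can be chosen so that*
$$\mathrm{sel}(\alpha\zeta^{\delta_{u_N}})<\mathrm{sel}(\alpha)$$
*for all $\zeta\in\mu_{\ell^N}(\overline{\mathbb Q}_\ell)$ outside a number of conjugacy classes over $k$ that is bounded independently of $N$.*

We need some notation and two lemmas. Let $\Sigma$ consist of $S$, $\ell$, $Q$ and the primes ramified in $L$. Let $L'$ be the compositum of the $L_N(\Sigma)$ and of the field cut out by $\alpha|_{\Gamma_L}$. Put $\Gamma_1=\Gamma_{L'}\cap\ker r$. It is a normal subgroup of $\Gamma_{\mathbb Q}$.

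**Lemma 5.2.** *There is $\sigma\in\Gamma_{L'}$ with distinct eigenvalues on $\bigoplus\bar r_i$, such that $\sigma-1$ is invertible on $W_d$ for every $d\in\mathcal D$.*

*Proof.* The extension $L'/L(\mu_\ell)$ is pro-$\ell$. So the prime-to-$\ell$ part of the element $\sigma_0$ of lemma 2.1 lies in $\Gamma_{L'}$, and it has the first property.

Let $\mathcal N$ be the Zariski closure of $r(\Gamma_{L'})$. The group $\mathcal G/\mathcal N$ is connected, reductive and solvable, so it is a torus. Its characters are Hodge–Tate characters of $\mathrm{Gal}(L'/L)$, hence powers of $\varepsilon$ up to finite order. Thus $\mathcal G=\mathcal N^0w(\mathbb G_m)$.

As $w$ acts trivially on the $W_d$, every open subgroup of $\Gamma_{L'}$ is Zariski dense in the image of $\mathcal G$ in $\prod\mathbf{GL}(W_d)$. For $d\in\mathcal D$, the function $\det(g-1,W_d)$ is not identically zero on $\mathcal G$. So a small perturbation in $\Gamma_{L'}$ gives the second property. $\square$

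**Lemma 5.3.** *Let $F\subset L$ and $d\in\mathcal D$. Let $W$ be a representation of $\Gamma_F$ whose restriction to $\Gamma_L$ is a direct sum of constituents of $W_d\otimes\alpha^d$. Then restriction to $\Gamma_1$ is injective on $H^1(F,W)$ and on $H^1(F,W^\vee(1))$.*

*Proof.* The Lie algebra of $\Gamma_F/\Gamma_1$ is an extension of the reductive Lie algebra of $r(\Gamma_L)$ by a sum of copies of $\mathbb Q_\ell(1)$. It acts semisimply on $W$ and $W^\vee(1)$, through its reductive quotient. Neither module contains the trivial representation or $\mathbb Q_\ell(1)$. So $H^1(\Gamma_F/\Gamma_1,-)$ vanishes on both, by the Hochschild–Serre sequence and Lazard's comparison theorem. $\square$

We will also use the following remark, which comes from dividing by minimal polynomials.

$(*)$ *If $f\in\mathcal O[X]$ vanishes at $m$ roots of unity of $\ell$-power order that are pairwise non-conjugate over $k$, then $\varpi^m$ divides $f(1)$.*

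*Proof of proposition 5.1.* Let $\sigma$ be as in lemma 5.2, and let $\kappa\in\Gamma_1$, to be chosen in step 3. By the Chebotarev theorem, there are primes $u_N\notin\Sigma$, split in $L_N(\Sigma)$, whose Frobenius elements $\varphi_N$ converge to $\sigma\kappa$ in the Galois group of the maximal extension unramified outside $\Sigma$. We may take them all to be auxiliary of level $N$. This proves the first assertion.

Let $d\in\mathcal D$, and let $F\subset L$ be the fixed field of the stabilizer of $d$ in $\Gamma_{\mathbb Q}$. By lemma 2.2, $F$ is totally imaginary. The class $\delta=\langle d,\delta_{u_N}\rangle$ is a character $\Gamma_F\to\mathbb Z/\ell^N$, trivial at the places above $\Sigma$.

By Shapiro's lemma, it suffices to study $H^1_f(F,W\otimes\zeta^\delta)$ for the irreducible factors $W$ of $\mathrm{Ind}_L^F(W_d\otimes\alpha^d)$. These satisfy the hypothesis of lemma 5.3. We show that, outside boundedly many classes of $\zeta$, the dimension increases for no pair $(d,W)$ and decreases for one.

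*Step 1: the Selmer complex.* Let $T\subset W$ be a stable lattice and $A=\mathcal O[X]/(X^{\ell^N}-1)$. Let $\Gamma_F$ act on $T\otimes A$ through the twist by $X^\delta$. For $v\mid\ell$, let $U_v\subset\tau_{\le1}C^\bullet(F_v,T)$ be the subcomplex with the same term in degree $0$ and with $H^1(U_v)=H^1_f(F_v,T)$. Put
$$D_N=\mathrm{Cone}\Big(C^\bullet(\Gamma_{F,\Sigma\cup\{u_N\}},T\otimes A)\oplus\bigoplus_{v\mid\ell}U_v\otimes A\to\bigoplus_{v\mid\ell}C^\bullet(F_v,T)\otimes A\Big)[-1].$$
This complex is perfect and commutes with specialization. Represent it by free modules in degrees $\ge0$. After specializing to $X=\zeta$ and inverting $\ell$, its $H^0$ vanishes and, by (2), its $H^1$ is $H^1_f(F,W\otimes\zeta^\delta)$. So the dimension of this group is a constant minus the rank at $\zeta$ of the differential $\partial:D_N^1\to D_N^2$.

At $X=1$, the complex differs from the one defined without $u_N$ by the cohomology of Frobenius on $T(-1)$ at the places above $u_N$. By lemma 5.2, this has bounded order for large $N$. So the torsion of $H^2$ at $X=1$ is bounded. In suitable bases, $\partial$ lifts to a matrix over $\mathcal O[X]$ of the form
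$$\mathrm{diag}(b_1,\dots,b_m,0,\dots,0)+(X-1)\partial_1+\cdots,$$
where $b_1\cdots b_m$ has bounded valuation. Apply $(*)$ to the upper left minor of size $m$. It shows that the dimension does not increase, outside boundedly many classes of $\zeta$.

Now choose $(d,W)$ with $H^1_f(F,W)\ne0$, and a $T$-valued cocycle $x$ representing a non-zero class. Extend it to a cocycle of $D_N$ at $X=1$. We will choose $\kappa$ so that the following holds.

$(**)$ *There is a constant $e_0$ such that, for large $N$, the cocycle $\ell^{N-e_0}x$ does not lift to a cocycle of $D_N/(\ell^N,(X-1)^2)$.*

This says that $\ell^{N-e_0}\partial_1x$ is not in the image of $\partial(1)$ modulo $\ell^N$. The first $m$ coordinates of $x$ are zero, and the $b_i$ divide $\ell^{N-e_0}$ for large $N$. So some entry $b$ of the lower right block of $\partial_1$ has bounded valuation.

The corresponding minor of size $m+1$ is $(X-1)f$, with $f(1)=\pm b_1\cdots b_mb$. By $(*)$, the rank of $\partial$ exceeds $m$ outside boundedly many classes. It remains to prove $(**)$.

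*Step 2: the obstruction.* By lemma 2.2, the Hodge–Tate weights of $W|_{\Gamma_L}$ at two conjugate embeddings are opposite. So $\nu(W)\le\frac12[F:\mathbb Q]\dim W$. As $F$ is totally imaginary, (3) gives a non-zero class in $H^1_f(F,W^\vee(1))$. Represent it by a cocycle $\xi$ with values in $T^\vee(1)$.

After multiplying $x$ and $\xi$ by a power of $\ell$, independent of $N$ and $\kappa$, we may assume the following.

- The cocycle $\xi$ is a coboundary at the places above $\Sigma$ that are prime to $\ell$. This follows from (2).
- For large $N$, both $x$ and $\xi$ are coboundaries at the places above $u_N$. This follows from lemma 5.2.
- We have $x\cup\xi=dz$ for a cochain $z$ on $\Gamma_{F,\Sigma}$ with values in $\mathcal O(1)$. Indeed, all the local invariants of $x\cup\xi$ vanish.

When $\gamma-1$ is invertible on $W$, put
$$h(\gamma)=\langle(\gamma-1)^{-1}x(\gamma),\xi(\gamma)\rangle-z(\gamma).$$
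Fix representatives $g$ of $\Gamma_F\backslash\Gamma_{\mathbb Q}$, including $1$, and put
$$\tilde h(\gamma)=\sum_g\varepsilon(g)^{-1}\langle d,gt\rangle\,h(g\gamma g^{-1}).$$
This function is defined and continuous near $\sigma\Gamma_1$.

Suppose that $\ell^ex$ lifts, and let $\ell^ex+(X-1)y$ be the global component of a lift. Then $dy=-\ell^e\delta\cup x$ modulo $\ell^N$. At $v\mid\ell$, the class of $y$ comes from $H^1_f(F_v,T)$. The cochain
$$\omega=y\cup\xi-\ell^e\delta\cup z$$
is a $2$-cocycle with values in $\mathcal O/\ell^N(1)$. Its invariants above $\Sigma$ vanish, since there $\delta=0$ and $y$ is orthogonal to $\xi$.

At a place above $u_N$, with Frobenius $\varphi$, write $\ell^ex=dx_0$ with $x_0=\ell^e(\varphi-1)^{-1}x(\varphi)$. Then $y-\delta\cup x_0$ is a cocycle, and
$$\omega=(y-\delta\cup x_0)\cup\xi+\delta\cup(x_0\cup\xi-\ell^ez).$$
The first term is a coboundary. In the second, $x_0\cup\xi-\ell^ez$ is an unramified cocycle whose value at $\varphi$ is $\ell^eh(\varphi)$.

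The places above $u_N$ are indexed by the elements $g$. At the place indexed by $g$, the Frobenius is $g\varphi_Ng^{-1}$, and $\delta$ takes the value $\varepsilon(g)^{-1}\langle d,gt\rangle$ on the normalized generator of tame inertia. The sum of the local invariants is zero, so
$$\ell^e\tilde h(\varphi_N)\equiv0\pmod{\ell^N}.$$
Therefore $(**)$ holds as soon as $\tilde h(\sigma\kappa)\ne0$.

*Step 3: the choice of $\kappa$.* On $\Gamma_1$, the maps $x_g(\gamma)=x(g\gamma g^{-1})$ and $\xi_g(\gamma)=\xi(g\gamma g^{-1})$ are homomorphisms. Let $\kappa=[\gamma,\gamma']$ with $\gamma,\gamma'\in\Gamma_1$. The relation $dz=x\cup\xi$ gives
$$\tilde h(\sigma\kappa)-\tilde h(\sigma)=\sum_g\varepsilon(g)^{-1}\langle d,gt\rangle\big(\langle x_g(\gamma),\xi_g(\gamma')\rangle-\langle x_g(\gamma'),\xi_g(\gamma)\rangle\big).\tag{5}$$

Let $Y\subset\bigoplus_g(W\oplus W^\vee(1))$ be the $k$-span of the image of $\Gamma_1$ under $(x_g,\xi_g)_g$. It is stable under $\Gamma_L$, acting on the summand indexed by $g$ through conjugation by $g$.

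Since $\alpha$ is separating, $\tau_{u_0}$ acts on the copies of $W$ by pairwise distinct scalars, and likewise on the copies of $W^\vee(1)$. Moreover, $W$ and $W^\vee(1)$ have different weights. So $Y$ is the direct sum of its projections to the individual copies.

For $g=1$, the two projections are stable under $\Gamma_F$, and they are non-zero by lemma 5.3. Hence they are $W$ and $W^\vee(1)$. As $\langle d,t\rangle\ne0$, the bilinear form on the right of (5) is not zero on $Y$. So it is non-zero for some $\gamma,\gamma'$, and one of $\tilde h(\sigma)$ and $\tilde h(\sigma[\gamma,\gamma'])$ is non-zero. Take $\kappa=1$ or $\kappa=[\gamma,\gamma']$ accordingly. $\square$

## 6. Results

**Proposition 6.1.** *Let $\alpha$ be a twist with values in $k$. Suppose that, for every $m$, there are an auxiliary prime $u\notin Q$ and $m$ roots of unity $\zeta$, pairwise non-conjugate over $k$, for which $H^j_{\alpha\zeta^{\delta_u}}$ is semisimple. Then $H^j_\alpha$ is semisimple.*

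*Proof.* Let $g=[\gamma,\gamma']$, with $\gamma\in\Gamma_L$ and $\gamma'\in\Gamma_1$. This element is killed by $r$ and by all characters of $\Gamma_L$. So it acts trivially on $R(\psi^{\alpha'})$ for every twist $\alpha'$. By (c), it acts trivially on $H^j_{\alpha'}$ whenever that space is semisimple.

By proposition 4.1, the module
$$P=H^j(Q\cup\{u\})\otimes_{\mathcal O[\Delta_Q],\alpha}\mathcal O$$
is free over $\mathcal O[X]/(X^{\ell^{N_u}}-1)$. The quotient $P/(X-1)$ is a lattice in $H^j_\alpha$ that does not depend on $u$. The matrix entries of $g-1$ on $P$ vanish at $m$ non-conjugate roots of unity. By $(*)$, we get $g\equiv1\pmod{\varpi^m}$ on this lattice. As $m$ is arbitrary, $g$ acts trivially on $H^j_\alpha$.

Suppose that $H^j_\alpha$ is not semisimple, and let $x$ be the cocycle of proposition 1.2. Then
$$(\gamma-1)x(\gamma')=x(g)=0$$
for all $\gamma$ and $\gamma'$. As $W$ has no invariants, $x$ vanishes on $\Gamma_1$. This contradicts lemma 5.3. $\square$

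*Proof of theorem B.* The last assertion was proved in section 1. For the first, we show by induction on $\mathrm{sel}(\alpha)$ that $H^j_\alpha$ is semisimple for every separating twist $\alpha$.

If $\mathrm{sel}(\alpha)=0$, this follows from propositions 1.2 and 4.1. Otherwise, take the primes $u_N$ of proposition 5.1. The group $\mu_{\ell^N}$ contains more than $N$ conjugacy classes over $k$, and the induction hypothesis applies to $\alpha\zeta^{\delta_{u_N}}$ for all but boundedly many of them. So proposition 6.1 applies to $\alpha$.

Now take $Q=\varnothing$. For an auxiliary prime $u$ of level $N$, the twist $\zeta^{\delta_u}$ is separating as soon as the order of $\zeta$ exceeds all the numbers $|\langle d-d',t\rangle|$. Such primes exist for every $N$. So proposition 6.1 applies to the trivial twist, for which $H^j_\alpha=IH^j(K)_\psi$. $\square$

*Proof of theorem A.* Finitely many $\pi_i$ occur at level $K$. For each of them, theorem 1.7 of [PT] gives a CM coefficient field and a set of primes of density one, such that $r_i$ is irreducible at every conjugation-invariant place above a prime of this set.

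Let $M$ be a CM field, Galois over $\mathbb Q$, that contains all these coefficient fields. The primes whose Frobenius in $M$ is complex conjugation have positive density. After intersecting with $\mathcal L$ and with the sets of [PT], theorem B applies to every $\psi$.

If $n\le6$, then $n_i\le 6$ for all $i$, and every $r_i$ is irreducible for $\ell$ in a set of density one by [Xi]. $\square$
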